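\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\fC}{\mathfrak C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ox}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\oo}{\infty}
\newcommand{\hA}{\widehat A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}

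\title{An entropic formula for the failure of Haag duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu and van Luijk showed that two commuting hyperfinite factors generating $B(\HH)$ satisfy Haag duality exactly when an iterated limit of conditional mutual informations is zero.
We compute this limit in all cases. It is the logarithm of the Jones--Kosaki--Longo index of the inclusion that measures the failure of Haag duality.
The formula covers finite and infinite index, and it extends from pure states to all factor states.

For spin systems, any limit below $\log 2$ therefore forces Haag duality, and this threshold is optimal.
Under an area law, the topological entanglement entropy is half the logarithm of the two-cone index, so its small values are quantized.
We also show that translation-invariant pure states attain every entropy density in $[0,\log d)$, where $d$ is the local dimension.
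This disproves the zero entropy density conjecture and the half-chain Haag duality conjecture.
\end{abstract}

\section{Introduction}

Two complementary parts of an infinite quantum system are described by commuting von Neumann algebras $A,B$ on a Hilbert space $\HH$, so that
\begin{equation}\label{eq:inclusion}
    A\subset B'.
\end{equation}
Haag duality is the statement that this inclusion is an equality \cite{Haag}.
Together with its approximate version, it underlies the operator-algebraic theory of anyons \cite{Naa12,Oga22}.
It has been established for cones in large classes of two-dimensional models \cite{Naa12,OPR,NPW,KO}, and it can fail in the presence of a non-abelian anyon \cite{WW} or of subsystem symmetries \cite{AHD}.
For mixed states, the commutant is taken inside $A\vee B$, and one speaks of relative Haag duality \cite{Oga25,AHD}.

When duality fails, the size of the inclusion \eqref{eq:inclusion} is measured by its index \cite{Jones,Kosaki,Longo}, and this number carries physical information.
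Naaijkens showed that the index for a pair of cones bounds the number of anyon types, and that it equals $4$ in the toric code \cite{Naa13}.
Fiedler, Naaijkens and Osborne interpreted it through secret sharing and argued that it is a counterpart of the topological entanglement entropy \cite{FNO}.
Relations between index and entropy go back to Pimsner and Popa \cite{PP}. They have been developed in quantum field theory \cite{LX,Xu,CHMP} and for general inclusions with a given conditional expectation \cite{Hollands,BGR}.

The closest earlier work is that of Liu and van Luijk \cite{LvL}.
They proved, for pure states, that Haag duality is equivalent to the vanishing of a limit of conditional mutual informations.
Their theorem does not say what a nonzero limit means.
They also deduced that two open problems on translation-invariant pure states of spin chains are equivalent: whether half-chain Haag duality always holds \cite{KMSW}, and whether the entropy density always vanishes \cite{FHM,FZ}.

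Here we identify the limit with the logarithm of the index, and we answer both questions in the negative.
Let $A,B$ be commuting von Neumann algebras, generated by increasing sequences $(A_n)$, $(B_n)$ of unital full matrix algebras.
Whereas \cite{LvL} requires $A\vee B=B(\HH)$, we only assume that
\begin{equation}
    \M:=A\vee B\quad\text{is a factor},\qquad\text{and we set}\qquad \hA:=B'\cap\M .
\end{equation}
Then $A'\cap\hA=\CC$, so $A\subset\hA$ is an irreducible inclusion of factors.
For $m\le n\le l$, put
\begin{equation}
    D_n:=A_n\vee B_n,\quad C_n:=D_n'\cap\M,\quad A_{m,n}:=A_m'\cap A_n,\quad D_{n,l}:=D_n'\cap D_l ,
\end{equation}
and define $B_{m,n}$ in the same way as $A_{m,n}$.
For a normal state $\omega$ on $\M$, let
\begin{equation}\label{eq:CMI}
    I(D_m:C_n\mid A_{m,n})_\omega:=\lim_{l\to\oo} I(D_m:D_{n,l}\mid A_{m,n})_\omega .
\end{equation}
The right-hand side is an increasing limit of finite-dimensional conditional mutual informations. All logarithms are natural.
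If $\M=B(\HH)$ and $\omega$ is pure, \eqref{eq:CMI} is the quantity used in \cite{LvL}:
\begin{equation}\label{eq:CMI-pure}
    I(D_m:C_n\mid A_{m,n})_\omega=S(D_m\vee A_{m,n})_\omega+S(D_m\vee B_{m,n})_\omega-S(A_{m,n})_\omega-S(B_{m,n})_\omega .
\end{equation}

\begin{introtheorem}\label{thm:A}
For every normal state $\omega$ on $\M$,
\begin{equation}\label{eq:main}
    \lim_{m\to\oo}\ \lim_{n\to\oo}\ I(D_m:C_n\mid A_{m,n})_\omega=\log\,[\hA:A]\ \in[0,\oo].
\end{equation}
The inner limit is non-increasing and the outer limit is non-decreasing.
In particular, the following are equivalent:
\begin{enumerate}[(a)]
    \item $A=\hA$;
    \item the inner limit is zero for every $m$ and every normal state;
    \item the double limit is smaller than $\log2$ for some normal state.
\end{enumerate}
The constant $\log 2$ cannot be increased, even for pure states.
\end{introtheorem}

The main theorem of \cite{LvL} is the statement that, for pure states on $B(\HH)$, one side of \eqref{eq:main} vanishes if and only if the other does.
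Theorem~\ref{thm:A} shows in addition that the double limit never depends on the normal state or on the approximating sequences.
No conditional expectation $\hA\to A$ is assumed. When the limit is finite, the proof constructs one.

In a spin system, $D_m$ is a ball, $C_n$ is the exterior of a larger ball, and $A_{m,n}$ is the part of a given region that lies between them.
The index can thus be computed from entropies of finite regions.
For a translation-invariant pure state on a chain, the half-chain index turns out to be $1$ if the entropy density is zero and $\oo$ otherwise.
Our second result shows that the latter case occurs.

\begin{introtheorem}\label{thm:B}
Consider spins of dimension $d\ge2$ on $\ZZ^\nu$, $\nu\ge1$, and let $0\le c<\log d$.
In the weak*-compact set of translation-invariant states with entropy density at least $c$, the pure states with entropy density exactly $c$ form a dense $G_\delta$.
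If $\nu=1$ and $c>0$, each of them violates half-chain Haag duality, with infinite index.
\end{introtheorem}

To our knowledge, the fastest entropy growth previously obtained for such states was the arbitrarily fast sublinear growth of Farkas and Zimbor\'as \cite{FZ}.

The inequality $\le$ in \eqref{eq:main} follows from the chain rule for relative entropy.
For the reverse inequality we take weak limits of recovery maps, as in \cite{LvL}.
In our case the recovery error does not tend to zero, and only a lower bound on the fidelity survives.
The new observation is that the normal part of the limiting map must be a multiple $\lambda\,\id$ of the identity, and that the fidelity bounds $\lambda$ from below.
An estimate for one state thereby becomes an operator inequality, which is the Pimsner--Popa inequality.
Theorem~\ref{thm:B} comes from a Baire category argument, in which an erasure-correcting code makes a state locally almost extremal while keeping its entropy density at least $c$.

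Section~\ref{sec:many-body} treats spin systems and contains the proof of Theorem~\ref{thm:B}.
Section~\ref{sec:entropy} provides two lemmas on the conditional entropy, and Section~\ref{sec:proof} proves Theorem~\ref{thm:A}.
Appendix~\ref{sec:normal} records what we need about normal parts of completely positive maps.

\section{Applications to quantum spin systems}\label{sec:many-body}

For $X\subset\ZZ^\nu$, let $\A_X=\bigotimes_X M_d(\CC)$, and write $\A=\A_{\ZZ^\nu}$.
Let $\omega$ be a factor state on $\A$, for instance a pure state or an extremal KMS state, with GNS representation $\pi$.
Put $M_X=\pi(\A_X)''$ and $\M=\pi(\A)''$.
In this section $A$ denotes a region and $B$ its complement, and
\begin{equation}
    \Ind_\omega(A):=[M_B'\cap\M:M_A].
\end{equation}
Let $D_r$ be the ball of radius $r$ around a fixed point, and let $A_{r,R}$, $B_{r,R}$ be the parts of $A$, $B$ in $D_R\setminus D_r$.
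Since $D_R$ is finite, $M_{D_R}'\cap\M=M_{D_R^c}$. Theorem~\ref{thm:A} therefore takes the following form.

\begin{theorem}\label{thm:spin}
For every factor state $\omega$ and every region $A$,
\begin{equation}\label{eq:spin}
    \lim_{r\to\oo}\lim_{R\to\oo}I(D_r:D_R^c\mid A_{r,R})_\omega=\log\Ind_\omega(A).
\end{equation}
Relative Haag duality $M_A=M_B'\cap\M$ holds if and only if this limit is smaller than $\log2$.
\end{theorem}

We will combine this with the theorem of Jones \cite{Jones}, extended to arbitrary factors by Kosaki \cite{Kosaki}, that the index of a subfactor belongs to
\begin{equation}\label{eq:Jones}
    \{4\cos^2(\pi/j):j=3,4,\dots\}\cup[4,\oo].
\end{equation}
The two smallest elements of this set are $1$ and $2$.

\subsection{Topological entanglement entropy in 2D}

Let $\nu=2$, let $\omega$ be pure, and let $A$ be a union of $p\ge1$ cones with disjoint closures.
Fix constants $\alpha,\gamma$.
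We say that the area law \cite{KP,LW} holds for $A$ \emph{with error $\delta$} if there are arbitrarily large $r$, and for each of them arbitrarily large $R$, such that
\begin{equation}\label{eq:area}
    \big|S(X)_\omega-\alpha|\partial X|+\gamma\,b_0(\partial X)\big|\le\delta
    \qquad\text{for } X=D_r\cup A_{r,R},\ D_r\cup B_{r,R},\ A_{r,R},\ B_{r,R}.
\end{equation}
Here $|\partial X|$ is the length of the boundary of the planar region $X$, and $b_0(\partial X)$ is its number of components.

\begin{corollary}\label{cor:area}
If the area law holds for $A$ with error $\delta$, then
\begin{equation}\label{eq:area-index}
    \big|\log\Ind_\omega(A)-2(p-1)\gamma\big|\le4\delta .
\end{equation}
In particular:
\begin{enumerate}[(i)]
    \item For a single cone, an error $\delta<\frac14\log2$ implies exact Haag duality.
    \item If the error can be taken arbitrarily small, then $\Ind_\omega(A)=e^{2(p-1)\gamma}$. If this holds for a pair of cones, then
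    \[
        e^{\gamma}\in\{2\cos(\pi/j):j=3,4,\dots\}\cup[2,\oo).
    \]
\end{enumerate}
\end{corollary}

\begin{proof}
Insert \eqref{eq:area} into \eqref{eq:CMI-pure}.
As in \cite[Sec.~2.1]{LvL}, the boundary lengths cancel, and for large $r$ the four boundaries have $1,1,p,p$ components.
Hence the conditional mutual information is within $4\delta$ of $2(p-1)\gamma$ at the chosen radii.
Both limits in \eqref{eq:spin} exist, so they may be taken along these radii. This gives \eqref{eq:area-index}, and (i) and (ii) follow from \eqref{eq:Jones}.
\end{proof}

For example, in (ii) the constant $\gamma$ cannot lie strictly between $0$ and $\frac12\log2$. No anyon theory is assumed in this conclusion.
The toric code value $\gamma=\log2$ gives the two-cone index $4$, in agreement with the direct computation in \cite{Naa13}.
We do not prove that the two-cone index equals the squared total quantum dimension in general. One inequality is shown in \cite{Naa13} under further hypotheses.

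The threshold also gives a test for approximate Haag duality.
By \cite[Thm.~2.5]{AHD}, this property is equivalent to each of the following two conditions:
$M_{X^c}'\subset M_{Y}$ whenever the cone $Y$ is obtained by widening the cone $X$;
and, for each apex and axis, Haag duality holds for all but countably many opening angles.
Haag duality for a dense set of angles follows from the second condition. It implies the first, by passing through an intermediate cone.
Thus a pure state satisfies approximate Haag duality if and only if, for each apex and axis, the limit \eqref{eq:spin} is below $\log2$ for a dense set of opening angles.

\subsection{Translation-invariant pure states with positive entropy density}

Let $\tau_x$ denote translation by $x\in\ZZ^\nu$, and let $K$ be the set of translation-invariant states on $\A$. It is compact and metrizable in the weak* topology.
With $Q_\ell=[0,\ell)^\nu\cap\ZZ^\nu$, the entropy density
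\begin{equation}\label{eq:density}
    s(\phi)=\lim_{\ell\to\oo}\frac{S(Q_\ell)_\phi}{|Q_\ell|}=\inf_\ell\frac{S(Q_\ell)_\phi}{|Q_\ell|}
\end{equation}
is an affine, upper semicontinuous function on $K$ \cite[Prop.~6.2.38]{BR}.
By \eqref{eq:density}, only the tracial state has $s=\log d$. So the range of $c$ in Theorem~\ref{thm:B} cannot be enlarged.

\begin{corollary}\label{cor:chain}
Let $\nu=1$ and let $\omega\in K$ be pure. The index of the half-chain $A=(-\oo,0]$ is $1$ if $s(\omega)=0$, and it is $\oo$ otherwise.
\end{corollary}

\begin{proof}
We use the computation of \cite[Sec.~2.2]{LvL}.
Let $S_n$ be the entropy of $n$ consecutive sites and let $D_n=(-n,n]$. Then \eqref{eq:CMI-pure} equals $2(S_{n+m}-S_{n-m})$.
By strong subadditivity, $S_{n+1}-S_n$ decreases to $s(\omega)$.
The inner limit in \eqref{eq:main} is therefore $4m\,s(\omega)$.
\end{proof}

The existence part of Theorem~\ref{thm:B} does not use Theorem~\ref{thm:A}, and it has three precursors.
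Pure states are known to be dense in $K$ for chains \cite{FNW}, through examples of zero entropy density.
Classically, a stationary process of positive entropy can be determined by its remote past and remote future together \cite{OW}.
Finally, Frisch and Tamuz proved a genericity statement of the same shape for the topological entropy of subshifts \cite{FT}.

We begin with a code that has prescribed marginals.
Equation~\eqref{eq:KL} below is the Knill--Laflamme condition \cite{KL} for the erasure of one tensor factor.

\begin{lemma}\label{lem:code}
Let $\rho$ be a density matrix on $\CC^q$ with rational eigenvalues, and let $0\le h<S(\rho)$.
For arbitrarily large $L$, there is a projection $P$ of rank $\lceil e^{Lh}\rceil$ on $(\CC^q)^{\ox L}$ such that
\begin{equation}\label{eq:KL}
    P\,a_t\,P=\Tr(\rho a)\,P,\qquad a\in M_q(\CC),\quad 1\le t\le L,
\end{equation}
where $a_t$ denotes $a$ acting on the $t$-th factor.
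\end{lemma}

\begin{proof}
Write $\rho=\sum_ip_i|i\rangle\langle i|$ and take $L$ such that all $Lp_i$ are integers.
Let $T$ be the set of words of length $L$ in which each letter $i$ occurs $Lp_i$ times.
By Stirling's formula, $\log|T|=LS(\rho)-O(\log L)$.
For each orbit $O\subset T$ under cyclic shifts, let $v_O=|O|^{-1/2}\sum_{w\in O}|w\rangle$.
These vectors are orthonormal. There are at least $|T|/L$ of them, which exceeds $\lceil e^{Lh}\rceil$ for large $L$.

If $i\ne j$, the operator $(|i\rangle\langle j|)_t$ changes the letter counts, so all its matrix elements between the $v_O$ vanish.
The operator $(|i\rangle\langle i|)_t$ is diagonal in the word basis, so its matrix elements between different orbits vanish.
Its expectation in $v_O$ is the probability that a uniformly random cyclic shift of a word in $O$ has the letter $i$ at position $t$. This probability is $p_i$.
Hence the projection onto the span of any $\lceil e^{Lh}\rceil$ of the $v_O$ satisfies \eqref{eq:KL}.
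\end{proof}

A state $\omega$ is pure if and only if $\eta=\omega$ is the only state with $\eta\le2\omega$.
The next lemma achieves this approximately on a given finite region.
We write $\|\cdot\|_X$ for the norm of a functional restricted to $\A_X$.

\begin{lemma}\label{lem:approx}
Let $\phi\in K$ and $0\le c<s(\phi)$. For every finite $X\subset\ZZ^\nu$ and $\eps>0$, there is a $\psi\in K$ with $c\le s(\psi)\le c+\eps$ such that
\begin{equation}\label{eq:approx}
    \|\eta-\phi\|_X\le5\eps\qquad\text{for every state $\eta$ on $\A$ with }\eta\le2\psi .
\end{equation}
The states $\eta$ are not assumed to be translation-invariant.
\end{lemma}

\begin{proof}
\emph{Construction.}
Tile $\ZZ^\nu$ by the cubes $Q+y$, where $Q=Q_\ell$ and $y\in\ell\ZZ^\nu$.
Call $x\in\ZZ^\nu$ \emph{good} if $X+x$ lies in a single cube, and \emph{bad} otherwise.
This depends only on $x$ modulo $\ell\ZZ^\nu$. Choose $\ell$ so large that the fraction of bad residue classes is at most $\eps$.
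By \eqref{eq:density}, $S(Q)_\phi>c|Q|$.
Choose a density matrix $\rho$ on $Q$ with rational eigenvalues, within trace-norm distance $\eps$ of the marginal of $\phi$, and with $S(\rho)>c|Q|$.

Apply Lemma~\ref{lem:code} with $h=c|Q|$ and $L\ge\eps^{-1}\log2$.
Place the $L$ tensor factors on a row of cubes $W=[0,L\ell)\times[0,\ell)^{\nu-1}$, so that $P\in\A_W$.
The translates of $W$ by $\Gamma=L\ell\ZZ\times(\ell\ZZ)^{\nu-1}$ tile the lattice.
Let $\psi_0$ be the product of copies of $P/\Tr P$ over these translates, and set
\begin{equation}
    \psi_x=\psi_0\circ\tau_x,\qquad \psi=\frac1{|W|}\sum_{x\in W}\psi_x\in K .
\end{equation}
Each $\psi_x$ has entropy density $|W|^{-1}\log\Tr P$.
On any finite region, the entropy of the mixture differs from the average entropy by at most $\log|W|$.
Hence $s(\psi)=|W|^{-1}\log\lceil e^{c|W|}\rceil\in[c,c+\eps]$.

\emph{Decomposition of $\eta$.}
Any two of the states $\psi_x$ are equal or disjoint.
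Indeed, for local $a,b,b'$ we have $\psi_x(b\,\tau_g(a)\,b')=\psi_x(a)\psi_x(bb')$ for all large $g\in\Gamma$.
So $\tau_g(a)\to\psi_x(a)1$ weakly in the GNS representation of $\psi_x$ as $g\to\oo$ in $\Gamma$.
If two of these representations have equivalent nonzero subrepresentations, the limits agree, and so do the states.

Let $z_x\in\A^{**}$ be the central support of $\psi_x$, and let $r_x$ be the number of $x'\in W$ with $\psi_{x'}=\psi_x$.
Distinct states among the $\psi_x$ have orthogonal central supports, so $\sum_{x\in W}z_x/r_x$ is the central support of $\psi$.
For a state $\eta\le2\psi$, the functionals $\eta_x=\eta(z_x\,\cdot\,)/r_x$ therefore satisfy
\begin{equation}\label{eq:decomp}
    \eta=\sum_{x\in W}\eta_x,\qquad 0\le\eta_x\le\frac2{|W|}\,\psi_x .
\end{equation}

\emph{Estimate.}
Let $x$ be good, say $X+x\subset Q+y\subset W+g$ with $y\in\ell\ZZ^\nu$ and $g\in\Gamma$. Put $P_x=\tau_{g-x}(P)$.
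Then $\psi_x(1-P_x)=0$, so $\eta_x(1-P_x)=0$.
For $a\in\A_X$, the Cauchy--Schwarz inequality and \eqref{eq:KL} give
\[
    \eta_x(a)=\eta_x(P_xaP_x)=\eta_x(1)\Tr\big(\rho\,\tau_{x-y}(a)\big).
\]
Since $\phi$ is translation-invariant, the choice of $\rho$ implies $\|\eta_x-\eta_x(1)\phi\|_X\le\eps\,\eta_x(1)$.
For bad $x$ this norm is at most $2\eta_x(1)$, and by \eqref{eq:decomp} the weights $\eta_x(1)$ of the bad $x$ add up to at most $2\eps$.
Summing over $x\in W$ gives \eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The set $K_c=\{\phi\in K:s(\phi)\ge c\}$ contains the tracial state, and it is compact because $s$ is upper semicontinuous.
For finite $X$ and $\delta>0$, let
\[
    U_{X,\delta}=\big\{\omega\in K_c:\ s(\omega)<c+\delta,\ \text{ and }\ \|\eta-\omega\|_X<\delta\text{ for all states }\eta\le2\omega\big\}.
\]

This set is open in $K_c$.
The first condition is open by upper semicontinuity.
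For the second, suppose that $\omega_i\to\omega$ and that there are states $\eta_i\le2\omega_i$ with $\|\eta_i-\omega_i\|_X\ge\delta$.
A weak* limit point $\eta$ of the $\eta_i$ satisfies $\eta\le2\omega$. It also satisfies $\|\eta-\omega\|_X\ge\delta$, because $\A_X$ is finite-dimensional.

The set is also dense.
Mixing with the tracial state shows that the states $\phi$ with $s(\phi)>c$ are dense in $K_c$.
Given such a $\phi$, apply Lemma~\ref{lem:approx} with any finite $X'\supset X$ and any $\eps<\delta/10$.
Taking $\eta=\psi$ in \eqref{eq:approx} gives $\|\psi-\phi\|_{X'}\le5\eps$.
Hence $\|\eta-\psi\|_X\le10\eps$ for all states $\eta\le2\psi$, and $\psi\in U_{X,\delta}$.
Since $X'$ and $\eps$ are arbitrary, $\phi$ is in the closure of $U_{X,\delta}$.

By Baire's theorem, the intersection of the $U_{X,1/j}$ over all finite $X$ and all $j\ge1$ is a dense $G_\delta$ in $K_c$.
It consists exactly of the pure states with entropy density $c$.
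The last assertion of the theorem is Corollary~\ref{cor:chain}.
\end{proof}

In particular, every non-tracial translation-invariant state is a weak* limit of translation-invariant pure states with the same entropy density.
Theorem~\ref{thm:B} also shows that the gaps in the claimed proofs of the two conjectures, which are discussed in \cite{LvL}, cannot be filled.
We make no claim that the states constructed here are ground states of short-range Hamiltonians.

\section{Two properties of the conditional entropy}\label{sec:entropy}

We use three standard facts about the relative entropy $D(\omega\|\phi)$ of a normal state $\omega$ and a normal positive functional $\phi$ on a von Neumann algebra $M$ \cite[Ch.~5]{OP}.
\begin{enumerate}[(R1)]
    \item It does not increase under restriction to a subalgebra. Its restrictions to an increasing sequence of subalgebras generating $M$ converge to $D(\omega\|\phi)$.
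    \item If $\psi\ge t\phi$ with $t>0$, then $D(\omega\|\psi)\le D(\omega\|\phi)-\log t$.
    \item If $E:M\to N$ is a normal conditional expectation and $\chi=\chi\circ E$ is a faithful normal state, then $D(\omega\|\chi)=D(\omega_N\|\chi_N)+D(\omega\|\omega\circ E)$ \cite[Thm.~5.15]{OP}.
\end{enumerate}
Here and below, a subscript denotes restriction to a subalgebra.

Let $F=M_q(\CC)$, let $M$ be $\sigma$-finite, and let $\omega$ be a normal state on $F\ox M$.
For a von Neumann subalgebra $X\subset M$, the conditional entropy is
\begin{equation}\label{eq:condent}
    H(F\mid X)_\omega=\log q-D(\omega_{F\ox X}\,\|\,\tr\ox\,\omega_X)\in[-\log q,\log q],
\end{equation}
where $\tr$ is the tracial state on $F$. By (R1), it decreases as $X$ grows.
If $X$ acts on $\mathcal K$ and $\Omega\in\CC^q\ox\mathcal K$ is a unit vector, then
\begin{equation}\label{eq:duality}
    H(F\mid X)_\Omega+H(F\mid X')_\Omega=0 .
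\end{equation}
This is \cite[Lemma~3.1]{LvL}, where it is derived from \cite[Eq.~(14)]{Hollands}.

\begin{lemma}\label{lem:continuity}
Let $(X_n)$ be an increasing sequence of von Neumann subalgebras of $M$ with $X=\bigvee_nX_n$, or a decreasing one with $X=\bigcap_nX_n$.
Then $H(F\mid X_n)_\omega\to H(F\mid X)_\omega$.
\end{lemma}

\begin{proof}
The increasing case is (R1).
In the decreasing case, represent $M$ faithfully on a space $\mathcal K$ such that $\omega$ is given by a vector in $\CC^q\ox\mathcal K$.
The commutants $X_n'$ increase and generate $X'$, so the claim follows from \eqref{eq:duality} and (R1).
\end{proof}

The second property is a conditional form of the familiar principle that the index bounds the loss of entropy under a conditional expectation \cite{PP,Hollands}.
For linear maps, we write $\Phi\succeq\Psi$ if $\Phi-\Psi$ is completely positive.

\begin{lemma}\label{lem:index-bound}
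Let $E:M\to N$ be a normal conditional expectation with $E\succeq\lambda\,\id$ for some $\lambda>0$. Then
\begin{equation}
    H(F\mid N)_\omega-H(F\mid M)_\omega\le-\log\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be a faithful normal state on $N$, let $0<\eps<1$, and put $\sigma=(1-\eps)\omega_N+\eps\varphi$.
Since $\lambda>0$, the expectation $E$ is faithful, and so is the state $\chi=\tr\ox(\sigma\circ E)$.
This state is invariant under the two conditional expectations $\tr\ox\,\id$ and $\id\ox E$.
Applying (R3) to the first gives
\[
    D(\omega\|\chi)=D(\omega_M\|\sigma\circ E)+D(\omega\|\tr\ox\,\omega_M)\ge D(\omega\|\tr\ox\,\omega_M).
\]
We have $\sigma\ge(1-\eps)\omega_N$, and complete positivity of $E-\lambda\,\id$ gives $\omega\circ(\id\ox E)\ge\lambda\omega$.
So (R3) for the second expectation, followed by (R2), gives
\begin{align*}
    D(\omega\|\chi)&=D(\omega_{F\ox N}\|\tr\ox\,\sigma)+D\big(\omega\,\|\,\omega\circ(\id\ox E)\big)\\
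    &\le D(\omega_{F\ox N}\|\tr\ox\,\omega_N)-\log(1-\eps)-\log\lambda .
\end{align*}
Combine the two inequalities, use \eqref{eq:condent}, and let $\eps\to0$.
\end{proof}

\section{An abstract entropic formula for the index}\label{sec:proof}

We return to the setting of Theorem~\ref{thm:A} and fix a normal state $\omega$ on $\M$.
Since $\M$ is a factor, the GNS representation of $\omega$ is faithful.
We may therefore assume that $\M$ acts on the GNS space $\HH$, with $\omega=\ip\Omega{(\,\cdot\,)\Omega}$.
This space is separable, so all subalgebras of $\M$ are $\sigma$-finite.

We use the Pimsner--Popa description of the Jones--Kosaki--Longo index of an inclusion of factors $N\subset M$ \cite{PP,BDH,Longo}:
\begin{equation}\label{eq:PP}
    [M:N]=\inf\big\{\lambda^{-1}:\ \lambda>0,\ E\succeq\lambda\,\id\text{ for some normal conditional expectation }E:M\to N\big\},
\end{equation}
with $\inf\emptyset=\oo$. The index is $1$ if and only if $N=M$.

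A von Neumann algebra $X$ containing a unital full matrix algebra $F$ factorizes as $X\cong F\ox(F'\cap X)$.
In particular, $\M\cong D_m\ox A_{m,n}\ox B_{m,n}\ox C_n$. It also follows that $C_n=\bigvee_lD_{n,l}$, and that, as $n\to\oo$,
\begin{equation}\label{eq:monotone-algebras}
\begin{aligned}
    A_{m,n}\ &\nearrow\ A_{m,\oo}:=A_m'\cap A,\\
    A_{m,n}\vee C_n=(A_m\vee B_n)'\cap\M\ &\searrow\ \hA_{m,\oo}:=A_m'\cap\hA .
\end{aligned}
\end{equation}
Write $I_{m,n}=I(D_m:C_n\mid A_{m,n})_\omega$.
By \eqref{eq:CMI} and Lemma~\ref{lem:continuity},
\begin{equation}\label{eq:Imn}
    I_{m,n}=H(D_m\mid A_{m,n})_\omega-H(D_m\mid A_{m,n}\vee C_n)_\omega .
\end{equation}
For a pure state on $B(\HH)$, \eqref{eq:duality} turns this into \eqref{eq:CMI-pure}.
The following lemma extends \cite[Lemma~4.2]{LvL}.

\begin{lemma}\label{lem:limits}
As $n\to\oo$, the sequence $I_{m,n}$ decreases to
\begin{equation}\label{eq:Delta}
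    \Delta_m:=H(D_m\mid A_{m,\oo})_\omega-H(D_m\mid\hA_{m,\oo})_\omega .
\end{equation}
Moreover, $0\le\Delta_m\le\Delta_{m+1}$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:monotone-algebras}, \eqref{eq:Imn} and Lemma~\ref{lem:continuity}.
For $m<n\le l$, the chain rule and strong subadditivity in finite dimensions give
\[
    I(D_{m+1}:D_{n,l}\mid A_{m+1,n})\ge I(D_m\vee A_{m,m+1}:D_{n,l}\mid A_{m+1,n})\ge I(D_m:D_{n,l}\mid A_{m,n})\ge0 .
\]
Let $l\to\oo$ and then $n\to\oo$.
\end{proof}

Next we need the recovery theorem of Fawzi and Renner \cite[Thm.~5.1]{FR}, in finite dimensions only.
In the Heisenberg picture, it says that for every state $\rho$ on a tensor product $X\ox Y\ox Z$ of matrix algebras there is a unital completely positive map $R:Y\ox Z\to Y$ with
\begin{equation}\label{eq:FR}
    \mathsf F\big(\rho,\ \rho_{X\ox Y}\circ(\id_X\ox R)\big)\ge e^{-I(X:Z\mid Y)_\rho/2}.
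\end{equation}
Here $\mathsf F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ in terms of density matrices.
We call a map $\Phi$ \emph{$X$-bimodular} if $\Phi(axb)=a\Phi(x)b$ for $a,b\in X$, and we write $\omega_\xi=\ip\xi{(\,\cdot\,)\xi}$ for $\xi\in\HH$.
The symbol $\Phi^\sharp$ denotes the normal part of $\Phi$, as constructed in Lemma~\ref{lem:normal}.

\begin{lemma}\label{lem:recovery}
Let $m\le n$ and $Y=B_{m,n}'\cap\M=D_m\vee A_{m,n}\vee C_n$.
There are a $D_m$-bimodular completely positive contraction $\Phi:Y\to D_m\vee A_{m,n}$ and a vector $\xi\in\HH$ with $\|\xi\|\le1$ such that
\begin{equation}\label{eq:recovery}
    \ip\Omega\xi\ge e^{-I_{m,n}/2}\qquad\text{and}\qquad\omega_\xi\le\omega\circ\Phi\quad\text{on }Y .
\end{equation}
\end{lemma}

\begin{proof}
For $l\ge n$, consider the matrix algebra $Y_l=D_m\vee A_{m,n}\vee D_{n,l}$.
Since $I(D_m:D_{n,l}\mid A_{m,n})\le I_{m,n}$, the bound \eqref{eq:FR} provides a $D_m$-bimodular unital completely positive map $\Phi_l:Y_l\to D_m\vee A_{m,n}$ with $\mathsf F(\omega_{Y_l},\omega\circ\Phi_l)\ge e^{-I_{m,n}/2}$.

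Let $(e_i)_{i\ge0}$ be an orthonormal basis of $\ell^2$.
By Uhlmann's theorem \cite{Uhlmann}, the fidelity is attained as an overlap of purifications, one of which may be prescribed.
So there is a unit vector $\Psi_l\in\HH\ox\ell^2$ that implements $\omega\circ\Phi_l$ on $Y_l\ox1$ and satisfies $\ip{\Omega\ox e_0}{\Psi_l}\ge e^{-I_{m,n}/2}$.
Let $\xi_l\in\HH$ be its component along $e_0$. Then
\[
    \|\xi_l\|\le1,\qquad\ip\Omega{\xi_l}\ge e^{-I_{m,n}/2},\qquad\omega_{\xi_l}\le\omega\circ\Phi_l\quad\text{on }Y_l .
\]

Take the limit $l\to\oo$ along a free ultrafilter.
The $\xi_l$ converge weakly to a vector $\xi$, which satisfies the same two numerical bounds.
The $\Phi_l$ converge pointwise on $\bigcup_lY_l$. The limit extends to a $D_m$-bimodular unital completely positive map $\Phi_\oo$ on the norm closure $\mathfrak Y$ of this union.
For $y\ge0$, the function $\zeta\mapsto\omega_\zeta(y)=\|y^{1/2}\zeta\|^2$ is weakly lower semicontinuous.
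Hence $\omega_\xi\le\omega\circ\Phi_\oo$ on each $Y_l$, and so on $\mathfrak Y$.
Since $\mathfrak Y$ is $\sigma$-weakly dense in $Y$, we may set $\Phi=\Phi_\oo^\sharp$.
By parts (i), (ii) and (iii) of Lemma~\ref{lem:normal}, respectively, this map is contractive, satisfies $\omega_\xi\le\omega\circ\Phi$ on $Y$, and is $D_m$-bimodular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:limits}, the limits are monotone as claimed, and the double limit is $\Delta:=\sup_m\Delta_m$.

\medskip\noindent\emph{Step 1: $\Delta\le\log[\hA:A]$.}
Let $E:\hA\to A$ be a normal conditional expectation with $E\succeq\lambda\,\id$, $\lambda>0$.
Since $E$ is $A_m$-bimodular, it restricts to a conditional expectation $\hA_{m,\oo}\to A_{m,\oo}$ with the same bound.
The algebra $\hA_{m,\oo}$ commutes with $D_m$.
So Lemma~\ref{lem:index-bound} applies with $F=D_m$, and \eqref{eq:Delta} gives $\Delta_m\le-\log\lambda$ for every $m$.
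Now use \eqref{eq:PP}.

\medskip\noindent\emph{Step 2: a limit of recovery maps.}
For the reverse inequality we may assume $\Delta<\oo$.
For each $m$, choose $n=n(m)$ with $I_{m,n}\le\Delta+1/m$, and let $\Phi_m,\xi_m$ be given by Lemma~\ref{lem:recovery} for this pair.

For $k\le m$, the algebra $\hA\vee B_k$ commutes with $B_{m,n}$, so it lies in the domain of $\Phi_m$.
Moreover, $\Phi_m(\hA)\subset A$.
Indeed, each $x\in\hA$ commutes with $B_m$, and by bimodularity so does $\Phi_m(x)$.
The range of $\Phi_m$ lies in $D_m\vee A_{m,n}\cong A_n\ox B_m$, where the commutant of $B_m$ is $A_n$.

Let $\fC$ be the norm closure of $\bigcup_k(\hA\vee B_k)$.
It contains every $D_k$, so it is $\sigma$-weakly dense in $\M$.
Along a free ultrafilter, let $\xi$ be the weak limit of the $\xi_m$, and let $\Phi$ be the pointwise $\sigma$-weak limit of the $\Phi_m$ on $\bigcup_k(\hA\vee B_k)$.
Then $\Phi$ extends to a completely positive contraction $\fC\to\M$ that is $D_k$-bimodular for every $k$.
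Using weak lower semicontinuity as in Lemma~\ref{lem:recovery}, we obtain
\begin{equation}\label{eq:limit-map}
    \Phi(\hA)\subset A,\qquad\ip\Omega\xi\ge e^{-\Delta/2},\qquad\omega_\xi\le\omega\circ\Phi\quad\text{on }\fC .
\end{equation}

\medskip\noindent\emph{Step 3: the Pimsner--Popa inequality.}
Consider the normal part $\Phi^\sharp:\M\to\M$.
By Lemma~\ref{lem:normal}(iii),
\[
    \Phi^\sharp(a)=a\,\Phi^\sharp(1)=\Phi^\sharp(1)\,a,\qquad a\in\textstyle\bigcup_kD_k .
\]
So $\Phi^\sharp(1)$ is central in the factor $\M$, and it equals $\lambda1$ for some $\lambda\ge0$.
By normality, $\Phi^\sharp=\lambda\,\id$ on all of $\M$.
Lemma~\ref{lem:normal}(ii) and \eqref{eq:limit-map} give $\omega_\xi\le\omega\circ\Phi^\sharp=\lambda\omega$.
Evaluating at $1$, we find
\begin{equation}\label{eq:lambda}
    \lambda\ge\|\xi\|^2\ge|\ip\Omega\xi|^2\ge e^{-\Delta}.
\end{equation}
By Lemma~\ref{lem:normal}(i), $\Phi\succeq\lambda\,\id$ on $\fC$.

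\medskip\noindent\emph{Step 4: a normal conditional expectation.}
The restriction $T=\Phi|_{\hA}:\hA\to A$ satisfies $T\succeq\lambda\,\id$, but we do not yet know that it is normal.
We rescale its normal part, as is done for expectations in \cite[Thm.~A.3]{CLTW}.
Apply Lemma~\ref{lem:normal} to $T$, with $\hA$ as both the von Neumann algebra and the dense subalgebra.
The resulting map $T^\sharp:\hA\to A$ is normal and $A_k$-bimodular for every $k$, hence $A$-bimodular.
Since $A$ is a factor, $T^\sharp(1)=t1$ for a scalar $t$, and $t\le1$ by part (i) of the lemma.
Part (ii), applied with the inclusion map $A\to\hA$, gives $T^\sharp\succeq\lambda\,\id$. In particular $t\ge\lambda>0$.
Thus $E=T^\sharp/t$ is a normal conditional expectation onto $A$ with $E\succeq T^\sharp\succeq\lambda\,\id$.
By \eqref{eq:PP} and \eqref{eq:lambda}, $[\hA:A]\le e^\Delta$. This proves \eqref{eq:main}.

\medskip\noindent\emph{Step 5: the threshold.}
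The implication (a)$\Rightarrow$(b) follows from \eqref{eq:Delta}, and (b)$\Rightarrow$(c) is clear.
If (c) holds, the index is smaller than $2$. By \eqref{eq:Jones} it equals $1$, which is (a).

For sharpness, let $N\subset M$ be an inclusion of hyperfinite $\mathrm{II}_1$ factors of index $4\cos^2(\pi/j)$, $j\ge4$.
Such inclusions exist and are irreducible \cite{Jones}.
On $L^2(M)$, put $A=N$ and $B=M'$.
Both are isomorphic to the hyperfinite $\mathrm{II}_1$ factor, so each is generated by an increasing sequence of matrix algebras.
We have $A\vee B=(N'\cap M)'=B(L^2(M))$ and $\hA=M\ne A$.
By \eqref{eq:main}, the double limit is $\log(4\cos^2(\pi/j))$ for every unit vector. For $j=4$ this is $\log2$.
\end{proof}

\begin{remark*}
In Step 5, one may generate each of $N$ and $M'$ by a half-infinite chain of qubits.
Hence every value in the discrete series of \eqref{eq:Jones} is the half-chain index of a pure state on a qubit chain.
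By Corollary~\ref{cor:chain}, such a state cannot be translation-invariant unless the index is $1$.
\end{remark*}

\appendix

\section{The normal part of a completely positive map}\label{sec:normal}

The following lemma is the standard decomposition into normal and singular parts \cite[Sec.~III.2]{Takesaki}.
We include the proof because we need it for maps that are defined only on a dense C*-subalgebra.

\begin{lemma}\label{lem:normal}
Let $M,N\subset B(\HH)$ be von Neumann algebras, let $\fC\subset M$ be a $\sigma$-weakly dense unital C*-subalgebra, and let $\Phi:\fC\to N$ be completely positive.
There is a normal completely positive map $\Phi^\sharp:M\to N$ with the following properties.
\begin{enumerate}[(i)]
    \item $\Phi\succeq\Phi^\sharp$ on $\fC$.
    \item Let $\Theta:N\to Z$ and $\Psi:M\to Z$ be normal completely positive maps into a von Neumann algebra $Z$, for instance normal positive functionals.
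    If $\Theta\circ\Phi\succeq\Psi$ on $\fC$, then $\Theta\circ\Phi^\sharp\succeq\Psi$ on $M$.
    \item If $\Phi$ is $X$-bimodular for a unital subalgebra $X\subset\fC\cap N$, then so is $\Phi^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
A completely positive map from $\fC$ into a von Neumann algebra has a unique normal extension to $\fC^{**}$, and this extension is completely positive.
Let $\widetilde\Phi:\fC^{**}\to N$ be the extension of $\Phi$.
The inclusion $\fC\subset M$ extends to a normal surjective $*$-homomorphism $\kappa:\fC^{**}\to M$, whose kernel is $(1-z)\fC^{**}$ for a central projection $z$.
Let $\iota:M\to z\fC^{**}$ be the inverse of the restriction of $\kappa$ to $z\fC^{**}$.
It is a normal $*$-isomorphism with $\kappa\circ\iota=\id$, and $\iota(x)=zx$ for $x\in\fC$.
Define $\Phi^\sharp=\widetilde\Phi\circ\iota$.

For $x\in\fC$, we have $\Phi(x)-\Phi^\sharp(x)=\widetilde\Phi((1-z)x)$. This proves (i).
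In (ii), the normal extension of $\Theta\circ\Phi-\Psi|_\fC$ is $\Theta\circ\widetilde\Phi-\Psi\circ\kappa$, so this map is completely positive. Composing it with $\iota$ gives the claim.
In (iii), $\widetilde\Phi$ is $X$-bimodular by normality, and $\iota(axb)=a\,\iota(x)\,b$ for $a,b\in\fC$ and $x\in M$. Hence $\Phi^\sharp$ is $X$-bimodular.
\end{proof}

\end{document}
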